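\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}^{n-1}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\rm ind}}
\newcommand{\ecc}{{\rm ecc}}
\newcommand{\one}{\mathbf{1}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Singular solutions in every convex domain]{Singular solutions to supercritical semilinear\\ elliptic equations in every convex domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study unbounded solutions of the Gelfand problem $-\Delta u=\lambda f(u)$ in a prescribed domain. Two facts are known:\\
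- For $3\le n\le 9$, extremal solutions are bounded, and in convex domains a bound on the Morse index gives an $L^\infty$ bound whenever $f$ is supercritical.\\
- For $n\ge10$, both statements fail in the ball for $f(t)=e^t$, but there are convex domains where the extremal solution for $e^t$ is bounded.\\
We prove that in \emph{every} smooth bounded convex domain of $\R^n$, $n\ge10$, there is a convex nonlinearity, equal to $e^t$ for large $t$, whose extremal solution is unbounded. This answers a question of Brezis. We also prove, for all $n\geq3$ and with no assumption on the Morse index, that solutions of a supercritical problem in a star-shaped domain can blow up only by converging to an unbounded $W^{1,2}$ solution. As a consequence, such a solution always exists.
\end{abstract}

\maketitle

\section{Introduction}
Let $\Omega\subset\R^n$, $n\ge3$, be a smooth bounded domain, and let $f:\R\to(0,\infty)$ be nondecreasing and of class $C^1$. For $\lambda\ge0$, we consider the Gelfand problem
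\begin{equation}\label{G}
\left\{
\begin{array}{ll}
-\Delta u=\lambda f(u)&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega.
\end{array}
\right.
\end{equation}
We write $F(t):=\int_0^tf(s)\,ds$ and $2^*:=\frac{2n}{n-2}$. By a \emph{singular solution} we mean an unbounded function $u\in W^{1,2}_0(\Omega)$ that satisfies $f(u)\in L^1(\Omega)$ and solves \eqref{G} in the sense of distributions. The \emph{Morse index} $\ind(u)$ of a classical or singular solution is the supremum of the dimensions of the subspaces of $C^1_c(\Omega)$ on which
$$
Q_u(\xi):=\int_\Omega\Big(|\nabla\xi|^2-\lambda f'(u)\xi^2\Big)\,dx
$$
is negative definite. A solution of index zero is called \emph{stable}.

Two classes of nonlinearities will appear. The first one is given by
\begin{equation}\label{convex}
f\text{ is convex}\qquad\text{and}\qquad \lim_{t\to\infty}\frac{f(t)}t=\infty .
\end{equation}
In this case there is $\lambda^\star\in(0,\infty)$ such that \eqref{G} has a minimal classical solution $u_\lambda$ for $\lambda<\lambda^\star$, and no solution for $\lambda>\lambda^\star$. The functions $u_\lambda$ are stable and increase, as $\lambda\uparrow\lambda^\star$, to the \emph{extremal solution} $u^\star$ (see \cite{BCMR,BV,Dup}). The second class consists of the supercritical nonlinearities, for which there are $\epsilon,t_0>0$ with
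\begin{equation}\label{super}
tf(t)\ge(2^*+\epsilon)F(t)\qquad\text{for all }t\ge t_0 .
\end{equation}

\subsection{The dimension vs the shape of the domain}
In the ball, with $f(t)=e^t$, the classical solutions of \eqref{G} were described by Joseph and Lundgren \cite{JL}. They form a curve that ends at the singular solution $-2\log|x|$. For $3\le n\le9$ the Morse index tends to infinity along this curve. For $n\ge10$ the whole curve is stable, and its endpoint is $u^\star$.

The low-dimensional half of this picture is now known in great generality. Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} proved that $u^\star$ is bounded for $n\le9$, for all $\Omega$ and all $f$ satisfying \eqref{convex}; see \cite{HZZ} for interior estimates with sign-changing $f$. Figalli and Zhang \cite{FZ} then showed that, if $3\le n\le9$, $\Omega$ is convex, and \eqref{super} holds, classical solutions with bounded Morse index are uniformly bounded. Results of this type go back to \cite{BL} in the subcritical case, and to \cite{DF} for the exponential.

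The restriction $n\le 9$ in these theorems is sharp in the ball. Whether it is sharp in another given domain is much less clear. D\'avila and Dupaigne \cite{DD} proved that, for $f(t)=e^t$ and $n\ge11$, the extremal solution remains singular in small perturbations of the ball. On the other hand, following an argument of Dancer, they showed that it is bounded in sufficiently thin convex domains, in every dimension. Brezis \cite[Open Problem 6.1]{B} asked the following:

\smallskip
\emph{If $n\ge10$ and $\Omega$ is a smooth bounded convex domain in which $e^t$ does not produce an unbounded extremal solution, is there another nonlinearity satisfying \eqref{convex} that does?}
\smallskip

\noindent
Recently, Yu and Zhou \cite{YZ} constructed such nonlinearities on thin ellipsoids, and a sufficient condition for a prescribed domain was given in \cite{Suff}. To our knowledge, the question has remained open for general convex domains. The size of the singular set of stable solutions, when there is one, is studied in \cite{FF}.

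\subsection{Main result: the critical dimension is ten in every convex domain}
We give an affirmative answer for all convex domains and all $n\geq 10$. Moreover, it is enough to modify the exponential on a bounded range of values of the solution.

\begin{thm}\label{main}
Let $n\ge10$, and let $\Omega\subset\R^n$ be a smooth bounded convex domain. There exists $f\in C^\infty(\R)$, with
$$
f>0,\qquad f'>0,\qquad f''>0,\qquad f(t)=e^t\quad\text{for all large }t,
$$
such that the extremal solution of \eqref{G} is unbounded. More precisely, there is a point $x_\star\in\Omega$ such that $u^\star\in C^\infty(\overline\Omega\setminus\{x_\star\})$ and
\begin{equation}\label{expansion}
u^\star(x)=\log\frac{2(n-2)}{\lambda^\star|x-x_\star|^2}+O\big(|x-x_\star|^{1/n}\big)\qquad\text{as }x\to x_\star .
\end{equation}
\end{thm}

This $f$ satisfies both \eqref{convex} and \eqref{super}, and the stable solutions $u_\lambda$ blow up as $\lambda\uparrow\lambda^\star$. Together with \cite{CFRS} and \cite[Theorem 1.1]{FZ}, this gives the following characterization.

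\begin{cor}\label{cor}
Let $n\ge3$, and fix a smooth bounded convex domain $\Omega\subset\R^n$. The following are equivalent:
\begin{enumerate}
\item[(i)] $n\le9$.
\item[(ii)] The extremal solution is bounded for every $f$ satisfying \eqref{convex}.
\item[(iii)] For every $f$ satisfying \eqref{super} and every $k\in\mathbb N$, the classical solutions of \eqref{G} with Morse index at most $k$ are uniformly bounded.
\end{enumerate}
\end{cor}

\subsection{About Theorem~\ref{main}: other domains and tools used in the proof}

\subsubsection{On the convexity of $\Omega$}
Let $\tau$ be the torsion function of $\Omega$, that is, $-\Delta\tau=1$ in $\Omega$ and $\tau=0$ on $\partial\Omega$. We only use the following property:
\begin{equation}\label{T}
\text{$\tau$ attains its maximum at a single point, and $D^2\tau$ is invertible there.}\tag{T}
\end{equation}
We check in Appendix~\ref{app} that \eqref{T} holds for all convex domains, and also for an open and dense set of smooth domains. Hence Theorem~\ref{main} and Corollary~\ref{cor}(i)$\Leftrightarrow$(ii) are true for generic domains of any topology.

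Some assumption on $\Omega$ is necessary. In an annulus $u^\star$ is a radial $W^{1,2}$ function, so it is bounded for every $f$ and every $n$.

\subsubsection{Main tools}
We create the singularity by changing the nonlinearity only near the maximum value of a smooth stable solution. Close to its maximum point such a solution looks like a paraboloid, whose level sets are ellipsoids. In a thin domain these ellipsoids are very eccentric, so the problem is not a perturbation of a radial one. The proof has two parts.\\
(i) \emph{Rounding} (Proposition~\ref{round}). We add to $f$ a small convex function supported near the top of the range of $u$. To first order, this adds to $u$ the Newtonian potential of a mass distribution with ellipsoidal level sets. The Hessian of this potential at the center is less eccentric than the Hessian of $u$. Each modification takes place at a much smaller scale than the previous ones, so the losses of stability do not accumulate. After finitely many steps the level sets near the maximum are as round as we wish. This is the main new ingredient.\\
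(ii) \emph{Gluing} (Section~\ref{sec:proof}). At the almost round maximum we insert a radial singular profile, adjusting its center and its height. The use of weighted spaces, with finitely many parameters to correct the low modes, follows \cite{CHS,DD}. In dimension $10$ the profile is only marginally stable, and we absorb the errors with a Hardy inequality with remainder, in the spirit of \cite{BV}.

\subsection{Singular solutions for a prescribed supercritical nonlinearity}
In Theorem~\ref{main} the nonlinearity is chosen after the domain. Suppose now that both are given. In the setting of \cite{FZ}, the $L^\infty$ norm and the Morse index diverge along the solution curve (see \cite[Theorem 1.4]{FZ} and \cite{Dan}). It is natural to ask whether the curve approaches a singular solution, as it does in the ball. The alternative would be bubbling: the solutions could develop higher and higher spikes while converging almost everywhere to a bounded function. The next theorem excludes this in every dimension, with no information on the Morse index.

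\begin{thm}\label{nobubble}
Let $n\ge3$, let $\Omega$ be a smooth bounded star-shaped domain, and assume that
\begin{equation}\label{weak}
\lim_{t\to\infty}\Big(t-2^*\frac{F(t)}{f(t)}\Big)=+\infty .
\end{equation}
Let $u_j$ be classical solutions of \eqref{G} with $\lambda=\lambda_j$, where $\sup_j\lambda_j<\infty$. If $u_j$ converges almost everywhere to a bounded function, then $\sup_j\|u_j\|_{L^\infty(\Omega)}<\infty$.
\end{thm}

Condition \eqref{weak} is weaker than \eqref{super}. For instance, it holds if $f(t)=t^{2^*-1}\log t$ for large $t$. As a consequence we obtain the following existence result.

\begin{thm}\label{existence}
Let $n\ge3$, let $\Omega$ be a smooth bounded star-shaped domain, and let $f$ satisfy \eqref{super}.
\begin{enumerate}
\item[(i)] Let $(\lambda_j,u_j)$ be classical solutions of \eqref{G} with $\|u_j\|_{L^\infty(\Omega)}\to\infty$. Then, along a subsequence, $\lambda_j\to\lambda\in(0,\infty)$ and $u_j\rightharpoonup u$ in $W^{1,2}_0(\Omega)$, where $u$ is a singular solution of \eqref{G} and $\ind(u)\le\liminf_j\ind(u_j)$.
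\item[(ii)] The connected component of the set of classical solutions that contains $(\lambda,u)=(0,0)$ contains such a sequence. In particular, \eqref{G} has a singular solution for some $\lambda>0$.
\end{enumerate}
\end{thm}

Singular solutions were previously constructed in the ball by ODE methods (see \cite{JL,MP,MN}), and in domains close to the ball by perturbation \cite{DD}. For pure powers, limits of solutions can be studied through a monotonicity formula and $\eps$-regularity \cite{Pac}, but these tools are not available for general $f$. We apply instead the Pohozaev identity to the part of the solution generated by its large values. This is related to the uniqueness proof for small $\lambda$ in \cite{Sch}.

\begin{rem}
By Theorem~\ref{existence}(i), in any dimension, a bound on the Morse index implies an $L^\infty$ bound unless \eqref{G} has a singular solution of finite index. Thus the higher-dimensional question raised in \cite[Remark 1.3]{FZ} reduces to the regularity of a single weak solution. Theorem~\ref{existence} gives no information on the size of the singular set of $u$.
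\end{rem}

\subsection{Structure of the paper}
Section~\ref{sec:tools} contains the rounding procedure and the analysis of the radial profile. We prove Theorem~\ref{main} in Section~\ref{sec:proof}. Theorems~\ref{nobubble} and~\ref{existence} are proved in Section~\ref{sec:bubble}, which is independent of the previous two. Appendix~\ref{app} deals with condition \eqref{T}.

\section{Technical tools on stable solutions and singular profiles}\label{sec:tools}
We denote by $B_r$ the ball of radius $r$ centered at the origin, and by $\one_E$ the indicator function of a set $E$. Radial functions are also regarded as functions of $r=|y|$. We write $\N[\rho]$ for the Newtonian potential of a compactly supported function $\rho$, so that $-\Delta\N[\rho]=\rho$ in $\R^n$ and $\N[\rho]\to0$ at infinity. Finally,
$$
H:=\frac{(n-2)^2}4
$$
is the constant in Hardy's inequality. Note that $2(n-2)\le H$ exactly when $n\ge10$.

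\subsection{Rounding the level sets near the maximum}
In this subsection $n\ge3$, and the parameter $\lambda$ is absorbed into $f$.

\begin{defn}\label{adm}
A pair $(f,u)\in C^\infty(\R)\times C^\infty(\overline\Omega)$ is \emph{admissible} if:
\begin{enumerate}
\item[(a)] $f,f',f''>0$, $-\Delta u=f(u)$ in $\Omega$, and $u=0$ on $\partial\Omega$;
\item[(b)] $u$ attains its maximum at a single point $x_u$, and $A_u:=-D^2u(x_u)$ is positive definite;
\item[(c)] $|x-x_u|^2f'(u(x))<H/2$ for all $x\in\overline\Omega$.
\end{enumerate}
We set $\ec{}c(u):=\log(a_{\max}/a_{\min})$, where $a_{\max}$ and $a_{\min}$ are the extreme eigenvalues of $A_u$.
\end{defn}

If $(f,u)$ is admissible and $c>0$, then $(cf(\cdot/c),cu)$ is admissible and has the same eccentricity. We can therefore prescribe the value of ${\rm tr}\,A_u=f(\max u)$.

\begin{lem}\label{step}
Given $L>0$, there exist $C_L\ge1$ and $\eta_L>0$, depending only on $n$ and $L$, with the following property. If $(f,u)$ is admissible, $\ecc(u)\le L$, and $0<\eta\le\eta_L$, then there is an admissible pair $(\tilde f,\tilde u)$ such that
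$$
\ecc(\tilde u)\le\Big(1-\frac\eta{C_L}\Big)\ecc(u)+C_L\eta^2 .
$$
\end{lem}

\begin{proof}
We may assume that $x_u=0$, that $A:=A_u={\rm diag}(a_1,\dots,a_n)$, and that ${\rm tr}\,A=1$. Then $e^{-L}/n\le a_i\le1$. Set $M:=u(0)$. In this proof the constants $C$, $K$, $R$, and those implicit in $O(\cdot)$, depend only on $n$ and $L$. The number $\eps>0$ is chosen last and may depend on $(f,u)$ and $\eta$.

Fix a smooth convex nondecreasing function $\gamma$ with $\gamma=0$ on $(-\infty,-1]$ and $\gamma(0)=1$, and define
$$
\tilde f(t):=f(t)+\eta\,\gamma\Big(\frac{t-M}{\eps^2}\Big).
$$
Clearly $\tilde f,\tilde f',\tilde f''>0$.

\smallskip\noindent{\bf Step 1: Construction of $\tilde u$.}
Let $R:=3(ne^L)^{1/2}$. By (b) and (c), for $\eps$ small we have
\begin{equation}\label{loc}
\{u\ge M-2\eps^2\}\subset B_{R\eps},\qquad (\eps^2+|x|^2)f'(u+\eps^2)\le\frac H2\quad\text{in }\Omega .
\end{equation}
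Consider
$$
\bar v(x):=K\eta\,\eps^2\Big(1+\frac{|x|^2}{\eps^2}\Big)^{-\frac{n-2}4}.
$$
A direct computation gives $-\Delta\bar v\ge H\bar v/(\eps^2+|x|^2)$. We choose $K$ so large that $\frac H2K(1+R^2)^{-(n+2)/4}\ge\gamma(1)$, and we require $K\eta\le1$. Then $\bar v\le\eps^2$, and \eqref{loc} and the convexity of $f$ yield
$$
\tilde f(u+\bar v)-f(u)\le\frac{H\,\bar v}{2(\eps^2+|x|^2)}+\eta\gamma(1)\one_{B_{R\eps}}\le\frac{H\,\bar v}{\eps^2+|x|^2}\le-\Delta\bar v .
$$
Thus $u+\bar v$ is a supersolution of the Dirichlet problem for $\tilde f$, while $u$ is a subsolution. We obtain a smooth solution $\tilde u$ with $u\le\tilde u\le u+\bar v$.

\smallskip\noindent{\bf Step 2: The new maximum.}
Set
$$
P_\eps(y):=\frac{u(\eps y)-M}{\eps^2},\qquad w_\eps(y):=\frac{(\tilde u-u)(\eps y)}{\eps^2},\qquad P(y):=-\frac12\,y\cdot Ay .
$$
Then $P_\eps\to P$ in $C^\infty_{\rm loc}$, $0\le w_\eps\le K\eta(1+|y|^2)^{-(n-2)/4}$, and
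$$
-\Delta w_\eps=\eta\gamma(P_\eps+w_\eps)+f\big(M+\eps^2(P_\eps+w_\eps)\big)-f(M+\eps^2P_\eps).
$$
By elliptic estimates, $w_\eps\to w$ in $C^2_{\rm loc}(\R^n)$ along a sequence $\eps\to0$. The limit satisfies $0\le w\le1$, tends to zero at infinity, and solves $-\Delta w=\eta\gamma(P+w)$. The right-hand side is supported in $B_R$, so $w=\eta\N[\gamma(P+w)]$. This gives first $\|w\|_{C^1(\R^n)}\le C\eta$, then $\|\gamma(P+w)-\gamma(P)\|_{C^1(\R^n)}\le C\eta$, and finally
$$
\big\|w-\eta\N[\gamma(P)]\big\|_{C^2(\R^n)}\le C\eta^2 .
$$
Also, $\|\N[\gamma(P)]\|_{C^3(\R^n)}\le C$. Hence, for $\eta_L$ small, $P+w$ is uniformly concave and attains its maximum at a point $y_*$ with $|y_*|\le C\eta$. At this point
$$
-D^2(P+w)(y_*)=A+\eta D+O(\eta^2),\qquad\text{where }D:=-D^2\N[\gamma(P)](0).
$$
Since $\tilde u(0)\ge M$ and $\tilde u\le u+\eps^2$, all maximum points of $\tilde u$ lie in $B_{R\eps}$ by \eqref{loc}. Moreover, $P_\eps+w_\eps\to P+w$ in $C^2(\overline B_R)$. Therefore, for small $\eps$ in our sequence, $\tilde u$ satisfies (b) and
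\begin{equation}\label{newA}
A_{\tilde u}=A+\eta D+O(\eta^2).
\end{equation}
To check (c), note that
$$
\tilde f'(\tilde u)\le f'(u+\eps^2)+\eta\gamma'(1)\eps^{-2}\one_{B_{R\eps}} .
$$
As $\eps\to0$, the function $|x-x_{\tilde u}|^2f'(u+\eps^2)$ converges uniformly to $|x|^2f'(u)<H/2$. This proves (c) outside $B_{R\eps}$. Inside $B_{R\eps}$ we have $|x-x_{\tilde u}|^2\tilde f'(\tilde u)\le4R^2\eta\gamma'(1)+o(1)$, which is less than $H/2$ if $\eta_L$ is small. So $(\tilde f,\tilde u)$ is admissible.

\smallskip\noindent{\bf Step 3: The eccentricity decreases.}
We compute $D$; the result is a form of the classical formula for the potential of an ellipsoid \cite{Kel}. Write $\gamma(P(y))=h(A^{1/2}y)$, where $h\in C^\infty_c(\R^n)$ is radial and $h(0)=1$. Taking Fourier transforms and substituting $\xi=A^{1/2}\zeta$, we find
$$
D_{ij}=\frac1{(2\pi)^n}\int_{\R^n}\frac{\xi_i\xi_j}{|\xi|^2}\,\widehat{\gamma(P)}(\xi)\,d\xi
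=\frac1{(2\pi)^n}\int_{\R^n}\frac{\sqrt{a_ia_j}\,\zeta_i\zeta_j}{\zeta\cdot A\zeta}\,\hat h(\zeta)\,d\zeta .
$$
Let $d\omega$ be the uniform probability measure on $\Sp$. Since $\hat h$ is radial,
$$
D={\rm diag}(a_1d_1,\dots,a_nd_n),\qquad d_i:=\int_{\Sp}\frac{\omega_i^2}{\omega\cdot A\omega}\,d\omega .
$$
Given $i\ne j$, let $A'$ be obtained from $A$ by exchanging $a_i$ and $a_j$. Symmetrizing in the variables $\omega_i,\omega_j$, we get
$$
d_i-d_j=\frac{a_j-a_i}2\int_{\Sp}\frac{(\omega_i^2-\omega_j^2)^2}{(\omega\cdot A\omega)(\omega\cdot A'\omega)}\,d\omega .
$$
Thus $d_i-d_j=\theta_{ij}\log(a_j/a_i)$ with $1/C\le\theta_{ij}\le C$. The eigenvalues of $A+\eta D$ are $a_i(1+\eta d_i)$, and
$$
\log\frac{a_j(1+\eta d_j)}{a_i(1+\eta d_i)}=(1-\eta\theta_{ij})\log\frac{a_j}{a_i}+O(\eta^2).
$$
For $\eta_L$ small we have $0<1-\eta\theta_{ij}\le1-\eta/C$. By \eqref{newA}, the eigenvalues of $A_{\tilde u}$ differ from those of $A+\eta D$ by $O(\eta^2)$, and the lemma follows.
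\end{proof}

The constants in Lemma~\ref{step} do not depend on the pair, so we can iterate it.

\begin{prop}\label{round}
If $\Omega$ satisfies \eqref{T}, there exist admissible pairs with arbitrarily small eccentricity.
\end{prop}

\begin{proof}
By the implicit function theorem, for small $\kappa>0$ the Dirichlet problem for $f_0(t):=e^{\kappa t}$ has a solution $u_0$ that tends to $\tau$ in $C^2(\overline\Omega)$ as $\kappa\to0$. By \eqref{T}, the pair $(f_0,u_0)$ is admissible if $\kappa$ is small.

Let $L:=\ecc(u_0)+1$, and fix $\eta\le\min\{\eta_L,C_L^{-2}\}$. Then $(1-\eta/C_L)L+C_L\eta^2\le L$, so Lemma~\ref{step} can be applied indefinitely with the same $L$ and $\eta$. The resulting pairs satisfy $\limsup_k\ecc(u_k)\le C_L^2\eta$, and $\eta$ is arbitrarily small.
\end{proof}

\subsection{A radial singular profile}
From now until the end of Section~\ref{sec:proof} we assume $n\ge10$. Unless otherwise stated, constants denoted by $C$ depend only on $n$. Fix a smooth nonincreasing function $\chi:\R\to[0,1]$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$, and set
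$$
V(y):=\frac{2(n-2)}{|y|^2}\,\chi(|y|)\le\frac H{|y|^2},\qquad\sigma:=\frac1n .
$$
The next lemma provides a solution that behaves like $-2\log|y|$ at the origin and like a round paraboloid at infinity.

\begin{lem}\label{profile}
There exist a smooth radial function $W$ on $\R^n\setminus\{0\}$ with $W'<0$, a smooth convex nondecreasing function $g:\R\to(0,\infty)$, and constants $G>0$, $c_0\in\R$, such that:
\begin{enumerate}
\item[(i)] $-\Delta W=g(W)$ and $g'(W)=V$ in $\R^n\setminus\{0\}$, and $W=-2\log|y|$ in $B_1$;
\item[(ii)] $g(s)=G$ for $s\le W(2)$, and $g(s)=2(n-2)e^s$ for $s\ge0$;
\item[(iii)] $W=-\frac G{2n}|y|^2+c_0+\N[g(W)-G]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $h:\R\to\R$ solve
$$
h''+(n-4)h'=2(n-2)\big(1-\chi(e^t)\big)h,\qquad h=2\quad\text{for }t\le0 .
$$
As long as $h>0$, the function $e^{(n-4)t}h'$ is nondecreasing. Hence $h'\ge0$ and $h\ge2$ on $\R$. With $t=\log r$, define $W(r):=-\int_0^th$. This is a decreasing diffeomorphism from $(0,\infty)$ onto $\R$, and
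$$
\Gamma:=-\Delta W=e^{-2t}\big(h'+(n-2)h\big)>0,\qquad\frac{d\Gamma}{dt}=-Vh=V\,\frac{dW}{dt}.
$$
Thus $g:=\Gamma\circ W^{-1}$ satisfies (i), and (ii) follows with $G:=\Gamma(2)$. Since $V$ is nonnegative and nonincreasing in $r$, the function $g$ is nondecreasing and convex. Finally, $W+\frac G{2n}|y|^2-\N[g(W)-G]$ is radial, harmonic outside the origin, and $O(|\log|y||)$ near the origin. So it is constant.
\end{proof}

It follows from (i) and (ii) that
\begin{equation}\label{gbounds}
(g+g'+g'')(W(y)+s)\le C|y|^{-2}\qquad\text{for }y\in B_3\setminus\{0\},\ |s|\le1 .
\end{equation}

We now invert the linearized operator $-\Delta-V$ among functions that vanish at the origin. This is possible if we allow an affine function at infinity. For an affine function $a$ we write $|a|:=|a(0)|+|\nabla a|$.

\begin{lem}\label{linear}
Let $k$ be measurable, with $|k|\le\Lambda|y|^{\sigma-2}\one_{B_3}$. There is a unique pair $(\varphi,a)$, with $\varphi\in C(\R^n)$, $\varphi=O(|y|^\sigma)$ near the origin, and $a$ affine, such that
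\begin{equation}\label{lin}
\varphi=\N[V\varphi+k]+a .
\end{equation}
Moreover,
\begin{equation}\label{linest}
|a|+\sup_{0<|y|\le3}\Big(|y|^{-\sigma}|\varphi(y)|+|y|^{1-\sigma}|\nabla\varphi(y)|\Big)\le C\Lambda .
\end{equation}
If $k_j\to k$ almost everywhere with the same $\Lambda$, then $a_j\to a$ and $\varphi_j\to\varphi$ uniformly in $\overline B_3$.
\end{lem}

\begin{proof}
We may assume $\Lambda=1$. We solve $-\Delta\varphi-V\varphi=k$ in $\R^n\setminus\{0\}$ by separating the spherical harmonics of degree $\ell\le1$ from the others. With $t=\log r$, a coefficient of degree $\ell$ must satisfy
\begin{equation}\label{mode}
\phi_{tt}+(n-2)\phi_t+\big(r^2V-\ell(\ell+n-2)\big)\phi=-r^2k_\ell,
\end{equation}
where $k_\ell$ is the corresponding coefficient of $k$.

\smallskip\noindent{\bf Degrees $\ell\le1$.}
For $t\le0$ the equation has constant coefficients, and the coefficient of $\phi$ is either $2(n-2)$ or $n-3$. Hence both characteristic roots have negative real part. Since $|r^2k_\ell|\le Ce^{\sigma t}$, variation of constants from $t=-\infty$ gives a solution with $|\phi|+|\phi_t|\le Ce^{\sigma t}$ for $t\le 0$. We continue it to all $t$. For $r\ge3$ it is a combination of $r^\ell$ and $r^{2-n-\ell}$, with coefficients bounded by $C$.

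\smallskip\noindent{\bf Degrees $\ell\ge2$.}
Let $k^\perp$ be the remaining part of $k$, so that $|k^\perp|\le C|y|^{\sigma-2}\one_{B_3}$. Consider the subspace of $\dot W^{1,2}(\R^n)$ formed by the functions with no components of degree $\ell\le1$. On it we have $\int|\nabla\xi|^2\ge2n\int|y|^{-2}\xi^2$, so the form $\int(|\nabla\xi|^2-V\xi^2)$ is coercive. As $V$ is radial and $k^\perp\in L^{2n/(n+2)}$, the Lax--Milgram theorem gives a solution of $-\Delta\varphi^\perp-V\varphi^\perp=k^\perp$ in this subspace. It is harmonic outside $B_3$ and tends to zero at infinity.

The radial function $m(r):=\|\varphi^\perp(r\,\cdot)\|_{L^2(\Sp)}$ belongs to $\dot W^{1,2}(\R^n)$. By Kato's inequality and the bound $2n|y|^{-2}-V\ge4|y|^{-2}$, it satisfies
$$
-\Delta m+4|y|^{-2}m\le C|y|^{\sigma-2}
$$
in the weak sense. On the other hand, since $\sigma(\sigma+n-2)<1$,
$$
\big(-\Delta+4|y|^{-2}\big)|y|^\sigma\ge3|y|^{\sigma-2}.
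$$
Testing with $(m-C|y|^\sigma)_+$, we get $m\le C|y|^\sigma$. Interior estimates on dyadic annuli now give $|\varphi^\perp|+|y||\nabla\varphi^\perp|\le C|y|^\sigma$.

\smallskip\noindent{\bf Conclusion.}
Let $\varphi$ be the sum of all these components. Then $\varphi=a+o(1)$ at infinity for some affine function $a$, and \eqref{linest} holds. The difference $\varphi-\N[V\varphi+k]$ is harmonic outside the origin and bounded near it. By Liouville's theorem it equals $a$.

To prove uniqueness, let $k=0$. For $\ell\le1$, no nontrivial solution of the homogeneous equation \eqref{mode} is $O(r^\sigma)$ as $r\to0$. For $\ell\ge2$, the coefficients of $\varphi$ vanish at $r=0$ and at infinity, and $r^2V<\ell(\ell+n-2)$, so they are zero by the maximum principle. Hence $\varphi=0$ and $a=0$. The last assertion follows from \eqref{linest}, the Arzel\`a--Ascoli theorem, dominated convergence in \eqref{lin}, and uniqueness.
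\end{proof}

We conclude this section with the form of Hardy's inequality that we need when $n=10$.

\begin{lem}\label{hardy}
There is a dimensional constant $c_H>0$ such that, for all $\xi\in C^1_c(\R^n)$,
$$
\int_{B_2}\Big(\frac H{|y|^2}+\frac{c_H}{|y|^{2-\sigma}}\Big)\xi^2\,dy+\frac{3H}4\int_{\R^n\setminus B_2}\frac{\xi^2}{|y|^2}\,dy\le\int_{\R^n}|\nabla\xi|^2\,dy .
$$
\end{lem}

\begin{proof}
Set $\zeta(t,\omega):=e^{(n-2)t/2}\xi(e^t\omega)$. Then $\int(|\nabla\xi|^2-H|y|^{-2}\xi^2)\,dy\ge\iint\zeta_t^2$, where the last integral is over $\R\times\Sp$. For fixed $\omega$ and $t<\log2<t'<\log3$ we have
$$
\zeta(t)^2\le2\zeta(t')^2+2(\log3-t)\int_\R\zeta_t^2 .
$$
Multiplying by $e^{\sigma t}$ and integrating in $t$, $t'$, and $\omega$, we obtain
$$
\int_{B_2}\frac{\xi^2}{|y|^{2-\sigma}}\,dy\le C\int_{B_3\setminus B_2}\frac{\xi^2}{|y|^2}\,dy+C\int_{\R^n}\Big(|\nabla\xi|^2-H\frac{\xi^2}{|y|^2}\Big)dy,
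$$
which implies the result.
\end{proof}

\section{Singular extremal solutions: Proof of Theorem~\ref{main}}\label{sec:proof}
By Proposition~\ref{domains}, it suffices to prove the theorem when $\Omega$ satisfies \eqref{T}. We shall choose, in this order, a large dimensional radius $R\geq3$, a small dimensional constant $\delta>0$, an admissible pair $(f_1,u_1)$, and a small scale $\eps>0$. Constants denoted by $C_1$ may depend on $\Omega$ and $(f_1,u_1)$, but not on $\eps$.

By Proposition~\ref{round}, after a translation and a normalization, we can take the pair so that $x_{u_1}=0$ and, with $M:=u_1(0)$,
\begin{equation}\label{pair}
f_1(M)=G,\qquad\Big|D^2u_1(0)+\frac Gn\,{\rm Id}\Big|\le\delta^2 .
\end{equation}
In particular, for $\delta$ small,
\begin{equation}\label{drop}
u_1(x)-M\le-\min\Big\{\frac G{4n}|x|^2,\frac1{C_1}\Big\}\qquad\text{in }\Omega .
\end{equation}

\subsection{The ansatz}
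Let $\mathcal K$ be the closed convex set of triples $(\psi,a,E)$, with $\psi\in C(\overline B_3)$, $a$ affine, and $E\in C^1(\overline\Omega)$, such that
$$
|\psi(y)|\le\delta|y|^\sigma,\qquad|a|\le\delta,\qquad\|E\|_{C^1(\overline\Omega)}\le\eps^{9/4}.
$$
Here $\psi$ corrects the profile, $a$ determines its center and its height, and $E$ corrects the solution in the rest of $\Omega$. Given such a triple, we define
$$
z:=-\frac nG\nabla a,\qquad y:=\frac x\eps-z,\qquad S(t):=\frac{t-M}{\eps^2}+c_0+a(0).
$$
The variables $x$ and $y$ are always related in this way. We then set
\begin{equation}\label{ansatz}
\rho:=\big(g(W+\psi)-G\big)\one_{B_3},\qquad u(x):=u_1(x)+\eps^2\N[\rho](y)+E(x),
\end{equation}
and
\begin{equation}\label{newf}
f^\flat(t):=G+\chi(S(t))\big(f_1(t)-G\big),\qquad f(t):=f^\flat(t)+g(S(t))-G .
\end{equation}
Our goal is to find a triple for which $-\Delta u=f(u)$ in $\Omega$ and $u=0$ on $\partial\Omega$.

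Introduce the error term
$$
\beta(y):=\frac{u_1(x)-M+E(x)}{\eps^2}+\frac G{2n}\big(|y+z|^2-|z|^2\big).
$$
By Lemma~\ref{profile}(iii) and the choice of $z$, we have the identity
\begin{equation}\label{identity}
S(u)=W+a+\beta+\N\big[(g(W+\psi)-g(W))\one_{B_3}\big].
\end{equation}

We first estimate $S(u)$ far from the center. By \eqref{gbounds} we have $0\le\rho\le C|y|^{-2}$, hence
\begin{equation}\label{far}
0\le\N[\rho](y)\le C|y|^{2-n}\qquad\text{for }|y|\ge3 .
\end{equation}
Since $|z|\le C\delta\le1$, it follows from \eqref{drop} that
$$
S(u)\le-\min\Big\{\frac G{16n}|y|^2,\frac1{C_1\eps^2}\Big\}+C\qquad\text{for }|y|\ge3 .
$$
We fix the dimensional radius $R\ge3$ so that, for $\eps$ small, $S(u)<W(2)$ whenever $|y|\ge R$.

Inside $B_R$, Taylor's formula and \eqref{pair} give, for $\eps$ small,
\begin{equation}\label{beta}
\|\beta\|_{C^1(\overline B_R)}\le C\delta^2+C_1\eps^{1/4}\le C\delta^2 .
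\end{equation}
Also, $|g(W+\psi)-g(W)|\le C\delta|y|^{\sigma-2}$ in $B_3$, so the last term in \eqref{identity} is bounded by $C\delta$. As $W(3)<W(2)$, we conclude that, for $\delta$ small and for every triple in $\mathcal K$,
\begin{equation}\label{levels}
|S(u)-W|\le C\delta\quad\text{for }|y|\le R,\qquad S(u)<W(2)<0\quad\text{for }|y|\ge3 .
\end{equation}

\subsection{The fixed point}
We define a map $(\psi,a,E)\mapsto(\psi^*,a^*,E^*)$ on $\mathcal K$.

\smallskip\noindent{\bf The inner problem.}
Let
$$
k:=\Big(g(W+\psi)-g(W)-V\psi+V\big(\beta-\beta(0)\big)\Big)\one_{B_3}.
$$
By Lemma~\ref{profile}(i), \eqref{gbounds}, and \eqref{beta}, we have $|k|\le C\delta^2|y|^{\sigma-2}$. Let $(\varphi,\bar a)$ be the pair given by Lemma~\ref{linear}, and set
$$
\psi^*:=\varphi+\beta-\beta(0)\quad\text{in }\overline B_3,\qquad a^*:=\bar a-\beta(0).
$$
Then
\begin{equation}\label{inner}
|\psi^*|+|y||\nabla\psi^*|\le C\delta^2|y|^\sigma,\qquad|a^*|\le C\delta^2 .
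\end{equation}

\smallskip\noindent{\bf The outer problem.}
Let $q:=f_1'(u_1)$. By Definition~\ref{adm}(c) and Hardy's inequality, $-\Delta-q$ is coercive on $W^{1,2}_0(\Omega)$. Let $E^*$ solve
$$
\left\{
\begin{array}{ll}
-\Delta E^*-qE^*=\mathcal R:=f^\flat(u)-f_1(u_1)-qE&\text{in }\Omega,\\
E^*=-\eps^2\N[\rho](y)&\text{on }\partial\Omega.
\end{array}
\right.
$$
Suppose that $|y|\le R$. Then $S(u)\ge-C$ by \eqref{levels}. At points where $\chi(S(u))\ne0$ we also have $S(u)\le2$, and hence $|u-M|\le C\eps^2$. Therefore $|f^\flat(u)-G|\le C_1\eps^2$. Since $|f_1(u_1)-G|+|qE|\le C_1\eps^2$ as well, we get $|\mathcal R|\le C_1\eps^2$.

If instead $|y|\ge R$, then $f^\flat(u)=f_1(u)$ by \eqref{levels}. Thus Taylor's formula and \eqref{far} give $|\mathcal R|\le C_1(\eps^2|y|^{2-n}+E^2)$.

Altogether, $\|\mathcal R\|_{L^{2n}(\Omega)}\le C_1\eps^{5/2}$. The boundary datum is the trace of a function whose $C^2$ norm near $\partial\Omega$ is at most $C_1\eps^n$. By $W^{2,2n}$ estimates and the Sobolev embedding,
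\begin{equation}\label{outer}
\|E^*\|_{C^{1,1/2}(\overline\Omega)}\le C_1\eps^{5/2}.
\end{equation}

\smallskip\noindent{\bf Existence of a solution.}
By \eqref{inner} and \eqref{outer}, if first $\delta$ and then $\eps$ are small, the map sends $\mathcal K$ into a relatively compact subset of $\mathcal K$. It is also continuous. Indeed, along a convergent sequence of triples, $k$, $\rho$, and $\mathcal R$ converge almost everywhere with the uniform bounds above, so we can use Lemma~\ref{linear} and dominated convergence. By Schauder's theorem there is a fixed point, which we denote by $(\psi,a,E)$.

At the fixed point $\varphi=\psi-\beta+\beta(0)$ in $B_3$. Hence $V\varphi+k=(g(W+\psi)-g(W))\one_{B_3}$, and \eqref{lin} becomes
$$
\psi=a+\beta+\N\big[(g(W+\psi)-g(W))\one_{B_3}\big]\qquad\text{in }B_3 .
$$
Comparing with \eqref{identity}, we find
\begin{equation}\label{core}
S(u)=W+\psi\qquad\text{for }|y|\le3 .
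\end{equation}
Together with \eqref{levels}, this shows that $\rho=g(S(u))-G$ in all of $\Omega$. Moreover, $-\Delta E=f^\flat(u)-f_1(u_1)$. Thus, in the sense of distributions,
$$
-\Delta u=f_1(u_1)+\rho+f^\flat(u)-f_1(u_1)=f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega .
$$
Since $|\nabla\N[\rho]|\le C/|y|$, we have $u\in W^{1,2}_0(\Omega)$ and $f(u)\in L^1(\Omega)$. Away from $x_\star:=\eps z$ the function $u$ is locally bounded, hence smooth. By \eqref{core}, $u(x)\to+\infty$ as $x\to x_\star$.

\subsection{Convexity, stability, and conclusion}
We first check that $f,f',f''>0$. Where $S(t)\le1$, we have $f=f_1+(g(S)-G)$, and the second term is nonnegative, nondecreasing, and convex. Where $S(t)\ge2$, we have $f=2(n-2)e^{S}$. In the remaining range, $f$ is a function of $S\in[1,2]$ that differs from $2(n-2)e^S$ by at most $C_1\eps^2$ in the $C^2$ norm. So the claim holds for $\eps$ small.

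We now prove that $u$ is stable. For $|y|\le3$, it follows from \eqref{newf}, \eqref{core}, and \eqref{gbounds} that, for $\eps$ small,
$$
\eps^2f'(u)\le g'(W+\psi)+C_1\eps^2\le V+C\delta|y|^{\sigma-2}.
$$
For $|y|\ge3$, \eqref{levels} and \eqref{far} give $f'(u)=f_1'(u)$ and $u\le u_1+C\eps^2$. Since $x_\star\to0$ as $\eps\to0$, Definition~\ref{adm}(c) implies that in this region
$$
\eps^2|y|^2f'(u)=|x-x_\star|^2f_1'(u)\le\frac{3H}4 .
$$
Recall that $V\le H|y|^{-2}$, because $n\ge10$, and that $V=0$ outside $B_2$. Hence, for $\delta$ small,
$$
\eps^2f'(u)\le\Big(\frac H{|y|^2}+\frac{c_H}{|y|^{2-\sigma}}\Big)\one_{B_2}(y)+\frac{3H}{4|y|^2}\one_{\R^n\setminus B_2}(y).
$$
By Lemma~\ref{hardy}, $\int_\Omega f'(u)\xi^2\le\int_\Omega|\nabla\xi|^2$ for all $\xi\in C^1_c(\Omega)$.

It remains to normalize. Define
$$
\bar u:=\frac u{\eps^2},\qquad\bar\lambda:=\frac{2(n-2)}{\eps^2}\,e^{c_0+a(0)-M/\eps^2},\qquad\bar f(t):=\frac{f(\eps^2t)}{\bar\lambda\,\eps^2}.
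$$
Then $\bar f,\bar f',\bar f''>0$, $\bar f(t)=e^t$ for large $t$, and $\bar u$ is a stable singular solution of $-\Delta\bar u=\bar\lambda\bar f(\bar u)$. Brezis and V\'azquez \cite[Theorem 3.1]{BV} proved that, if the nonlinearity is positive, increasing, and satisfies \eqref{convex}, then an unbounded stable weak solution in $W^{1,2}_0(\Omega)$ is the extremal solution, and its parameter is $\lambda^\star$. Therefore $\bar\lambda=\lambda^\star$ and $\bar u=u^\star$ for the nonlinearity $\bar f$. Finally, for $|y|\le1$, \eqref{core} gives
$$
\lambda^\star e^{u^\star}=\frac{2(n-2)}{\eps^2}\,e^{W+\psi}=\frac{2(n-2)}{|x-x_\star|^2}\,e^{\psi},
$$
which proves \eqref{expansion}. \qed

\section{Absence of bubbling: Proofs of Theorems~\ref{nobubble} and~\ref{existence}}\label{sec:bubble}
In this section $n\ge3$. We choose the origin so that $x\cdot\nu\ge0$ on $\partial\Omega$, where $\nu$ is the outer normal, and we write
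$$
Zw:=w+\frac2{n-2}\,x\cdot\nabla w .
$$
If $w\in C^2(\overline\Omega)$ vanishes on $\partial\Omega$, the Rellich--Pohozaev identity reads
\begin{equation}\label{poho}
\int_\Omega(-\Delta w)\,Zw\,dx=-\frac1{n-2}\int_{\partial\Omega}(x\cdot\nu)(\partial_\nu w)^2\le0 .
\end{equation}
Also, if $\Phi\in C^1(\R)$ and $\Phi(0)=0$, an integration by parts gives
\begin{equation}\label{parts}
\int_\Omega\Phi'(w)\,Zw\,dx=\int_\Omega\big(w\Phi'(w)-2^*\Phi(w)\big)\,dx .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{nobubble}]
It is enough to show that every subsequence has a bounded subsequence. So we may assume that $\lambda_j>0$ and $\lambda_j\to\lambda\ge0$. Let $u\in L^\infty(\Omega)$ be the limit of $u_j$, and let $v\in C^1(\overline\Omega)$ solve $-\Delta v=\lambda f(u)$ with zero boundary values. Set
$$
\kappa:=1+\max_{\overline\Omega}Zv,\qquad J(t):=(t-\kappa)f(t)-2^*F(t).
$$
By \eqref{weak} and the bound $f(t)\ge f(0)>0$ for $t\geq0$, we have $J(t)\to+\infty$ as $t\to\infty$. Let $T$ be a minimum point of $J$ on $[\|u\|_{L^\infty(\Omega)},\infty)$. We claim that $u_j\le T$ for all large $j$.

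Define $\Phi(t):=\int_0^t(f(s)-f(T))_+\,ds$. We split $u_j=v_j+w_j$, where $v_j$ and $w_j$ vanish on $\partial\Omega$ and
$$
-\Delta v_j=\lambda_jf(\min\{u_j,T\}),\qquad-\Delta w_j=\lambda_j\Phi'(u_j).
$$
Both right-hand sides are Lipschitz, so $v_j,w_j\in C^2(\overline\Omega)$. The first one is uniformly bounded and converges almost everywhere to $\lambda f(u)$, because $u\le T$. Hence $v_j\to v$ in $C^1(\overline\Omega)$, and $Zv_j\le\kappa$ for large $j$.

We apply \eqref{poho} to $w_j$. Since $Zw_j=Zu_j-Zv_j\ge Zu_j-\kappa$ and $\Phi'\ge0$, it follows from \eqref{parts} that
\begin{equation}\label{key}
\int_\Omega\Big((u_j-\kappa)\Phi'(u_j)-2^*\Phi(u_j)\Big)\,dx\le0 .
\end{equation}
The integrand vanishes where $u_j\le T$. For $t>T$, a direct computation and the choice of $T$ give
$$
(t-\kappa)\Phi'(t)-2^*\Phi(t)=J(t)-J(T)+(2^*-1)f(T)(t-T)>0 .
$$
Thus \eqref{key} forces $u_j\le T$ in $\Omega$.
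\end{proof}

\begin{proof}[Proof of Theorem~\ref{existence}]
By \eqref{super}, $f$ grows superlinearly, so $f(t)\ge ct$ for all $t\ge0$ and some $c>0$. Testing \eqref{G} with the first Dirichlet eigenfunction, we see that classical solutions exist only for $\lambda$ in a bounded interval.

Let $u$ be a classical solution with $\lambda>0$. By \eqref{poho} and \eqref{parts}, $\int_\Omega(uf(u)-2^*F(u))\le0$. On the other hand, \eqref{super} gives $tf(t)-2^*F(t)\ge\frac\epsilon{2^*+\epsilon}\,tf(t)-C$ for $t\ge0$. Therefore
\begin{equation}\label{energy}
\int_\Omega uf(u)\,dx\le C,\qquad\int_\Omega|\nabla u|^2\,dx\le C\lambda,
\end{equation}
where $C$ depends only on $f$ and $\Omega$.

We prove (i). Along a subsequence, $\lambda_j\to\lambda\ge0$, and $u_j\to u$ weakly in $W^{1,2}_0(\Omega)$ and almost everywhere. By \eqref{energy} the functions $f(u_j)$ are equi-integrable, so they converge to $f(u)$ in $L^1(\Omega)$, and $u$ is a weak solution of \eqref{G}. Since \eqref{super} implies \eqref{weak}, Theorem~\ref{nobubble} shows that $u$ is unbounded. In particular $u\not\equiv0$, so $\lambda>0$ by \eqref{energy}.

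For the bound on the index we argue as in \cite[Proposition 2.3]{FZ}. Let $X\subset C^1_c(\Omega)$ be a finite-dimensional space on which $Q_u$ is negative definite. Suppose that, for infinitely many $j$, there is $\xi_j\in X$ with $\|\xi_j\|_{C^1}=1$ and $Q_{u_j}(\xi_j)\ge0$. A subsequence of $\xi_j$ converges in $C^1$ to some $\xi\in X\setminus\{0\}$. As $f'\ge0$, Fatou's lemma gives $Q_u(\xi)\ge0$, a contradiction. Hence $\ind(u_j)\ge\dim X$ for large $j$.

To prove (ii), we write \eqref{G} as $u=\lambda(-\Delta)^{-1}f(u)$ in $C(\overline\Omega)$. The right-hand side is a compact map of $(\lambda,u)$ that vanishes for $\lambda=0$. By the Leray--Schauder--Rabinowitz theorem \cite[Theorem 3.2]{Rab}, the component of the solution set that contains $(0,0)$ is unbounded in $[0,\infty)\times C(\overline\Omega)$. Since $\lambda$ is bounded, $\|u\|_{L^\infty(\Omega)}$ is unbounded on this component.
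\end{proof}

\appendix

\section{Domains whose torsion function has a single nondegenerate maximum}\label{app}

\begin{prop}\label{domains}
Every smooth bounded convex domain satisfies \eqref{T}. Moreover, among smooth bounded domains, \eqref{T} is preserved by small $C^3$ perturbations, and it can be achieved by an arbitrarily small $C^\infty$ perturbation.
\end{prop}

\begin{proof}
The first statement is a standard consequence of two concavity theorems, which are also cited in \cite{Suff} in connection with Brezis' question. Let $\Omega$ be convex. By Kennington's theorem \cite{Ken}, $v:=-\sqrt\tau$ is convex. It solves
$$
\Delta v=h(v,\nabla v):=\frac{1+2|\nabla v|^2}{-2v}.
$$
Korevaar and Lewis \cite[Theorem 1]{KL} proved that a smooth convex solution of $\Delta v=h(v,\nabla v)>0$ in a connected open set has a Hessian of constant rank, provided that $1/h(\cdot,p)$ is convex for each $p$. In our case this function is affine. For small $\delta>0$, the function $v-\delta|x|^2$ has an interior minimum point, where $D^2v\ge2\delta\,{\rm Id}$. Hence $D^2v>0$ throughout $\Omega$. So $\tau=v^2$ has a single maximum point, and at that point $D^2\tau=2vD^2v<0$.

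The stability of \eqref{T} under $C^3$ perturbations follows from Schauder estimates. For the last statement, consider
$$
\Omega_{b,c}:=\{x\in\Omega:\ \tau(x)+b\cdot x>c\},\qquad b\in\R^n,\quad|b|\ll c\ll1 .
$$
By Hopf's lemma, $\Omega_{b,c}$ is a smooth domain that converges smoothly to $\Omega$ as $c\to0$. Its torsion function is $\tau+b\cdot x-c$. By Sard's theorem, for almost every $b$ all the critical points of this function are nondegenerate. Also, the convex function $b\mapsto\max_{\overline\Omega}(\tau+b\cdot x)$ is differentiable almost everywhere, and at a point of differentiability the maximizer is unique. Thus $\Omega_{b,c}$ satisfies \eqref{T} for almost every small $b$.
\end{proof}

\end{document}
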